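\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\vr}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\II}{\mathfrak{I}}
\newcommand{\czl}{\mu^-_{\mathrm{CZ}}}

\begin{document}

\title{Periodic orbits near partially degenerate fixed points in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an isolated fixed point of a smooth symplectic map in dimension four with multipliers $1,1,e^{\pm2\pi i\theta}$, where $\theta$ is irrational. We prove that if its index is $+1$ then periodic orbits accumulate on it. No twist, finite type or Diophantine condition is imposed, and the conclusion fails for every other possible value of the index. As a consequence, we obtain the sharp lower bound of three simple closed orbits for possibly degenerate Reeb flows on the standard five-sphere, under index conditions weaker than dynamical convexity. The proofs use a normal form modulo powers of the ideal of the fixed point and the common index jump theorem of Y.~Long and C.~Zhu.
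\end{abstract}

\maketitle

\section{Introduction}

Which fixed points of a symplectic map are limits of periodic orbits? The classical answer is the theorem of Birkhoff and Lewis \cite{BL,Mo}. It applies to an elliptic fixed point without low order resonances whose Birkhoff normal form has a non-degenerate twist. This suffices for generic maps. When one has to count the periodic orbits of a \emph{given} system, however, the twist is not available. Variational methods only provide homological information about a fixed point, and one would like this information alone to force further orbits.

Hingston discovered that it sometimes does, first for closed geodesics \cite{Hi1} and then for Hamiltonian diffeomorphisms of tori \cite{Hi2}. The relevant fixed points, now called symplectically degenerate maxima (SDM), are at the center of Ginzburg's proof of the Conley conjecture \cite{Gi} and have a counterpart for Reeb flows \cite{GHHM}; see the survey \cite{GG2}. The theorems about SDMs have two limitations. They do not say that the new orbits pass near the fixed point, and they require \emph{all} multipliers to be equal to one. On surfaces the first limitation was removed by Yan \cite{Ya}, and the second one is vacuous for a degenerate point.

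From dimension four on, a fixed point can be an extremum in its degenerate directions and rotate in the other ones. Such points obstruct multiplicity results. Think of the irrational ellipsoid $E(a_1,a_2,a_3)$ in $\R^6$ and let $a_3$ tend to infinity. The two remaining closed characteristics acquire the multiplier one, and their iterates account for all of the positive equivariant symplectic homology of the ball. Hence Morse inequalities and index iteration cannot exclude a compact hypersurface with just these two orbits. One has to know whether a partially degenerate extremum creates periodic orbits.

In this paper we show that it does, in dimension four and for an irrational rotation (Theorem \ref{thm:main}). The orbits we find accumulate on the fixed point. The difficulty is that there is no reason for the degenerate directions to be tangent to an invariant surface. The extremum may be flat, so Taylor series can miss it entirely, and the long orbits that one expects around it may all resonate with the normal rotation. We prove that these resonances cannot destroy all periodic orbits. We then deduce the existence of three closed orbits for a class of degenerate Reeb flows on $S^5$ for which the known lower bound was at most two (Theorem \ref{thm:three} and Corollary \ref{cor:three}).

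\vskip .2cm
\noindent{\bf Organization of the paper.} Section \ref{sec:results} contains the statements. Section \ref{sec:background} collects the facts on local homology and indexes needed for the application. The normal form is constructed in Section \ref{sec:nf} and the main theorem is proved in Section \ref{sec:proof}; these two sections do not use Floer theory. The application is proved in Section \ref{sec:three}.

\section{Statement of the results}
\label{sec:results}

\subsection{Main result}

All maps and forms are of class $C^\infty$. The index of an isolated fixed point of $\vr$ is the local degree of $\Id-\vr$.

\begin{theorem}
\label{thm:main}
Let $\vr$ be a symplectomorphism defined near $0\in\R^4$ having the origin as an isolated fixed point. Suppose that the eigenvalues of $D\vr(0)$ are $1,1,e^{2\pi i\theta},e^{-2\pi i\theta}$ with $\theta\notin\Q$, and that the index of the origin is $+1$. Then every neighborhood of the origin contains infinitely many periodic orbits of $\vr$.
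\end{theorem}

\begin{remark}
The eigenvalue one is allowed to have a Jordan block. We will see that a fixed point with these eigenvalues has index at most one, with equality precisely when a reduced Hamiltonian on the degenerate plane has an extremum. The hypothesis on the index is sharp. Take the product of an irrational rotation with the time-one map of $y^2+x^3$, $y^2-x^4$ or $\operatorname{Re}(x+iy)^j$, $j\geq3$. These maps realize every index $\leq0$ and have no periodic orbit besides the origin.
\end{remark}

\begin{remark}
Long periodic orbits near a normally elliptic slow manifold have been studied in singular perturbation theory, notably by Gelfreich and Lerman \cite{GL}. There one stays away from the normal resonances. In our situation there is no parameter to vary, and the main case of the proof is the one in which \emph{every} available orbit is resonant.
\end{remark}

Applying the theorem to the iterates of a Poincar\'e map we obtain the following.

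\begin{corollary}
Let $\ga$ be a closed orbit of a Reeb flow on a five-manifold. Suppose that one pair of multipliers of $\ga$ lies on the unit circle and does not consist of roots of unity, while the other pair consists of $q$-th roots of unity. Then either other closed orbits accumulate on $\ga$, or the Poincar\'e map of $\ga^q$ has index $\leq0$.
\end{corollary}

\subsection{Multiplicity of closed Reeb orbits on the five-sphere}

It is conjectured that every contact form supporting the standard structure on $S^5$, or equivalently every star-shaped hypersurface in $\R^6$, has at least three simple closed orbits. For an isolated closed orbit $\ga$, not necessarily simple, let $HF_*(\ga)$ be the local Floer homology of its Poincar\'e map, with rational coefficients and graded by the Conley--Zehnder index. Let $\Delta(\ga)$ be the mean index. The orbit is an \emph{SDM} if $HF_{\Delta(\ga)+2}(\ga)\neq0$.

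\begin{theorem}
\label{thm:three}
A contact form on the standard contact sphere $S^5$ has at least three simple closed orbits in each of the following cases:
\begin{itemize}
\item[(A)] $HF_j(\ga)=0$ for every $j\leq2$ and every isolated closed orbit $\ga$.
\item[(B)] $HF_j(\ga)=0$ for every $j\leq1$ and every isolated closed orbit $\ga$, and no closed orbit is an SDM.
\end{itemize}
\end{theorem}

Local Floer homology vanishes below the lower semicontinuous extension $\czl$ of the Conley--Zehnder index. This gives the next statement.

\begin{corollary}
\label{cor:three}
Suppose that every closed orbit of a contact form on the standard $S^5$ satisfies $\czl\geq3$. Then there are at least three simple closed orbits. The condition $\czl\geq2$ suffices if no closed orbit is an SDM.
\end{corollary}

The irrational ellipsoids show that the bound is sharp. Three orbits were found by Wang, Hu and Long \cite{WHL} for convex hypersurfaces. They are also known under dynamical convexity, that is, when $\czl\geq4$; see Ginzburg and G\"urel \cite{GG3}, and \c{C}ineli, Ginzburg and G\"urel \cite{CGG} for the sharp bound in all dimensions. Weaker index conditions suffice for \emph{non-degenerate} forms \cite{GK,DLLW,FZ}. For degenerate forms with $\czl\geq2$ or $\czl\geq3$, the best previous bound that we know of is two, due to Abreu and Macarini \cite{AM}.

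\begin{remark}
We do not prove the three orbit conjecture without index conditions. Theorem \ref{thm:main} also says nothing about fixed points all of whose multipliers are roots of unity, or about higher dimensions.
\end{remark}

\section{Background on local homology and index theory}
\label{sec:background}

In this section we fix a contact form on the standard $S^5$ with finitely many simple closed orbits.

\subsection{Local Floer homology}

Let $2r(\ga)$ be the algebraic multiplicity of the multiplier one of a closed orbit $\ga$. Write the Krein-positive multipliers different from $\pm1$ as $e^{2\pi ia}$, repeated according to multiplicity, and call the numbers $a\in\R/\Z$ the \emph{angles} of $\ga$. Put $\sigma(\ga)=\sum_a(1-2\{a\})$, where $\{a\}$ is the fractional part. By the splitting and persistence theorems for local Floer homology \cite{Gi,GG1},
\begin{equation}
\label{eq:split}
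HF_{\Delta(\ga)+\sigma(\ga)+h}(\ga)\cong L_h(\ga),\qquad h\in\Z,
\end{equation}
where $L_*(\ga)$ has the following properties.
\begin{itemize}
\item[(a)] It is the local Morse homology of an isolated critical point of a function on $\R^{2r}$, $r=r(\ga)$, with degrees shifted to lie in $[-r,r]$. In particular, it is one-dimensional if $L_r\neq0$ or $L_{-r}\neq0$.
\item[(b)] $L_*(\ga^k)\cong L_*(\ga)$ whenever $r(\ga^k)=r(\ga)$.
\end{itemize}
Thus $HF_*(\ga)$ is supported in $[\Delta(\ga)-2,\Delta(\ga)+2]$, and an SDM has $r=2$ and even mean index. The Euler characteristic of $HF_*(\ga)$ is the index of the Poincar\'e map.

\subsection{Equivariant symplectic homology}

The positive $S^1$-equivariant symplectic homology is $\Q$ in the degrees $4,6,8,\dots$ and zero otherwise. Let $b_j$ be its Betti numbers. Denote by $SH_*(\ga)$ its local version, by $\chi(\ga)$ the Euler characteristic of $SH_*(\ga)$, and put $M_j=\sum_\ga\dim SH_j(\ga)$. We use the following results.
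\begin{itemize}
\item[(S1)] $\dim SH_j(\ga)\leq\dim HF_j(\ga)$. For simple orbits the two groups are isomorphic \cite{Fe}. The general case follows by transfer from the cyclic cover of a tubular neighborhood in which $\ga$ becomes simple; cf.\ \cite{McL}.
\item[(S2)] There are closed orbits $\ga_4,\ga_6,\dots$, called \emph{carriers}, with strictly increasing actions and $SH_j(\ga_j)\neq0$. All simple orbits having infinitely many iterates among the carriers have the same ratio of action to mean index \cite{GG3}.
\item[(S3)] No simple orbit is an SDM, since a simple SDM forces infinitely many simple closed orbits \cite{GHHM,GG3}.
\item[(S4)] The sequence $k\mapsto\chi(x^k)$ is periodic. Its mean $\hat\chi(x)$ satisfies $\sum\hat\chi(x)/\Delta(x)=1/2$, where the sum is over the simple orbits with positive mean index \cite{GGo}.
\item[(S5)] Suppose that the $M_j$ are finite and vanish for $j<0$. Then $\sum_{j\leq n}(-1)^jM_j\leq\sum_{j\leq n}(-1)^jb_j$ for odd $n$. If the $M_j$ also vanish for odd $j$, then $M_j=b_j$ for all $j$. These are the Morse inequalities of the action filtration.
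\end{itemize}

\subsection{Common index jumps}

Let $x_i$ be finitely many simple orbits with positive mean index. Fix an even $q\in\N$ divisible by the orders of all multipliers that are roots of unity and by the periods in (S4). Given a small $\ep>0$, a \emph{jump} consists of $d\in2\N$ and $k_i\in q\N$ such that the numbers
\begin{equation}
\label{eq:jump}
k_i\Delta(x_i)-d,\qquad k_ia\bmod\Z\quad(a\text{ an angle of }x_i)
\end{equation}
lie in $(-\ep,\ep)$. The next lemma is the arithmetic content of the common index jump theorem of Long and Zhu \cite{LZ} and of its symmetric version \cite{DLW}.

\begin{lemma}
\label{lemma:jump}
There are jumps with arbitrarily large $d$. For each jump there is an \emph{opposite} jump, in which the non-zero numbers in \eqref{eq:jump} have the reverse signs.
\end{lemma}

\begin{proof}
Consider the points $\big(d/(q\Delta(x_i)),\,da/\Delta(x_i)\big)_{i,a}$, $d\in2\N$, of a torus, where we fix real lifts of the angles. They are recurrent and dense in a closed subgroup. If such a point is close to zero, let $k_i$ be the multiple of $q$ nearest to $d/\Delta(x_i)$. The numbers \eqref{eq:jump} are then the image of the point under a fixed linear isomorphism. The subgroup is symmetric about zero.
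\end{proof}

\section{A normal form along the ideal of the fixed point}
\label{sec:nf}

Write $\R^4=\R^2\times\C$ with coordinates $(z,w)$, and $X_H=J\nabla H$. The flow of $I=\pi|w|^2$ is $R_t(z,w)=(z,e^{2\pi it}w)$. The usual normal form has an error which is small compared with $|z|+|w|$, and this is useless for a flat extremum. As in finite determinacy arguments in singularity theory, we work instead modulo powers of a Jacobian ideal in the ring of smooth germs. Elements of an ideal that depend on $t\in[0,1]$ are understood to have coefficients smooth in $t$.

\begin{proposition}
\label{prop:nf}
Let $\vr$ be as in Theorem \ref{thm:main} and let $N\geq3$. Up to the sign of $\theta$ and a symplectic change of coordinates, $\vr$ or $\vr^{-1}$ is the time-one map of a Hamiltonian
\[
G+P_t,\qquad G=\theta I+F(z,I),
\]
with the following properties. The function $F_0=F(\cdot,0)$ vanishes at the origin, which is an isolated critical point and a degenerate strict minimum. Moreover $\partial_IF(0,0)=0$, and $P_t\in\II^N$, where $\II$ is the ideal generated by the components of $\nabla F_0$ and $w$.
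\end{proposition}

\begin{proof}
{\bf Step 1: a first approximation.} After a linear change of coordinates, $D\vr(0)=U\oplus e^{2\pi i\theta}$ with $U$ unipotent and as close to $\Id$ as we wish. The set $\{w\circ\vr=w\}$ is a symplectic surface tangent to the $z$-plane. Straighten it to $\{w=0\}$ by a symplectic change of coordinates tangent to the identity. This multiplies the vector $\vr(p)-p$ by a matrix depending smoothly on $p$ and equal to $\Id$ at the origin. Hence, on $\{w=0\}$, the $w$-component of $\vr-\Id$ equals its $z$-component multiplied by a matrix which vanishes at the origin. The same holds for $\psi=R_{-\theta}\circ\vr$.

Let $K$ be the generating function of $\psi$ defined by
\[
\psi(p)-p=J\nabla K\big(\tfrac12(p+\psi(p))\big),\qquad K(0)=0,
\]
and put $K_0=K(\cdot,0)$. The Hessian $D^2K(0)$ is small, and its only possibly non-zero block is the degenerate matrix $D^2K_0(0)$. By Taylor's formula, $\nabla K(p)$ is obtained from $\psi(p)-p$ by an invertible matrix which is block diagonal at the origin. So $\partial_wK(z,0)=C(z)\nabla K_0(z)$ with $C(0)=0$. Set $f=(\nabla K_0,\operatorname{Re}w,\operatorname{Im}w)$ and let $\II$ be the ideal generated by $f_1,\dots,f_4$. Expanding in $w$, we see that $K-K_0$ is a quadratic form in $f$ whose coefficients vanish at the origin.

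The isotopy $\psi_t$ with generating functions $tK$ has the Hamiltonian $p\mapsto K(p')$, where $p=p'+\frac t2J\nabla K(p')$. Since $\nabla K\cdot J\nabla K=0$, the difference $K(p)-K(p')$ is a quadratic form in $\nabla K(p)$, hence in $f$, with coefficients of the size of $D^2K$. Therefore the isotopy $R_{t\theta}\circ\psi_t$, which ends at $\vr$, is generated by
\[
G_0+P_t,\qquad G_0=\theta I+K_0,
\]
where $P_t$ is a quadratic form in $f$ whose coefficients at the origin are $O(|U-\Id|)$.

\vskip .2cm
{\bf Step 2: quadratic terms.} Let $V_m$ be the space of homogeneous polynomials of degree $m$ in four variables. The circle acts on it by rotating the last two variables. Write $V_m=V_m^0\oplus V_m^\perp$, where $V_m^0$ is the invariant part and $V_m^\perp$ is the sum of the other isotypic components. For a germ $a:(\R^2,0)\to V_m$ put $[a]=a(z)(f)$. Every element of $\II^m$ is congruent to some $[a]$ modulo $\II^{m+1}$.

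The brackets $\{G_0,f_i\}$ are linear combinations of the $f_j$. Their coefficients, as well as the brackets $\{f_i,f_j\}$, are universal functions of $\theta$ and $S=D^2K_0(z)$. In a bracket with $G_0$ or with an element of $\II^2$, the terms in which a coefficient is differentiated gain one power of $\II$. Thus, for $a$ with values in $V_2$ and $b$ with values in $V_m$,
\begin{equation}
\label{eq:frozen}
\{G_0,[b]\}\equiv[L_Sb],\qquad\{[a],[b]\}\equiv[(a,b)_S]\pmod{\II^{m+1}}.
\end{equation}
Here $L_S$ is linear, $(\cdot,\cdot)_S$ is bilinear, and both act pointwise in $z$. For $S=0$ the operator $L_S$ is, up to sign, $\theta$ times the generator of the circle action.

Take $b_t$ with values in $V_2$ and $b_0=b_1$. Let $h_t^s$ be the flow, in the time $s$, of the Hamiltonian $[b_t]$. It preserves all powers of $\II$. Changing variables by $h_t^1$ conjugates the time-one map of a Hamiltonian $H_t$ and replaces $H_t$ by
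\[
H_t\circ h_t^1-\int_0^1[\dot b_t]\circ h_t^s\,ds.
\]
By \eqref{eq:frozen}, composition with $h^s_t$ is computed modulo $\II^3$ by solving a finite dimensional linear differential equation for each $z$. So if $H_t\equiv G_0+[a_t]$, the new Hamiltonian is congruent to $G_0+[\Psi(S,a_t,b_t,\dot b_t)]$. Here $\Psi$ is a universal smooth function and, with the appropriate sign convention for the bracket,
\[
\Psi=a+L_Sb-\dot b+O\big(|a|^2+|b|^2+|\dot b|^2\big).
\]
We want $\Psi$ to be equal to a time independent $c\in V^0_2$. This is a differential equation for $b_t$ with the boundary condition $b_1=b_0$. At $S=0$, $a=0$, the linearization of the map $(b_0,c)\mapsto b_1-b_0$ is
\[
V_2^\perp\oplus V_2^0\to V_2,\qquad(b_0,c)\mapsto(e^{L_0}-\Id)b_0-c.
\]
It is an isomorphism because $\theta$ is irrational. If $U$ is close enough to $\Id$, the implicit function theorem gives small solutions $b_t(z)$ and $c(z)$, smooth in $(t,z)$ for $z$ near $0$.

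Now $G=G_0+[c]$ has the form $\theta I+F(z,I)$ and the remainder is in $\II^3$. As $c$ is small, $\nabla F_0$ and $w$ still generate $\II$. The Hessian of $F_0$ at the origin is degenerate. We have $\partial_IF(0,0)=0$ because this number is small and the multipliers have not changed.

\vskip .2cm
{\bf Step 3: higher terms.} Suppose that the remainder is congruent to $[a_t]$ modulo $\II^{m+1}$, with $a_t$ in $V_m$ and $m\geq3$. Proceed as before with $b_t$ in $V_m$. Since $\{\II^m,\II^m\}\subset\II^{m+1}$, the equation is now linear:
\[
a_t+Lb_t-\dot b_t=c,\qquad\text{where }\{G,[b]\}\equiv[Lb].
\]
The operator $L=L(z)$ commutes with the circle action. At $z=0$ it differs from $L_0$ by a nilpotent operator, because $SJ$ is nilpotent there, $\{f_1,f_2\}=\pm\det S$ vanishes and $\partial_IF=0$. Hence $(b_0,c)\mapsto(e^L-\Id)b_0-\int_0^1e^{tL}c\,dt$ is an isomorphism from $V_m^\perp\oplus V_m^0$ to $V_m$ for $z$ near $0$. We add $[c]$ to $G$, and the remainder moves to $\II^{m+1}$. After finitely many steps it lies in $\II^N$.

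\vskip .2cm
{\bf Step 4: the index.} Along the flow, $\nabla G$ satisfies a linear differential equation. Integrating it gives $\vr-\Id=E\,\nabla G$ for a matrix function $E$ with
\[
E(0)=J\int_0^1e^{tD^2G(0)J}\,dt,\qquad\det E(0)>0.
\]
Since $\nabla G=(\partial_zF,\,2\pi(\theta+\partial_IF)w)$, the origin is an isolated zero of $\nabla F_0$, and its degree is the index of $\vr$. This degree is the alternating sum of the ranks of the critical groups of $F_0$. In the plane the even groups vanish unless the point is a strict extremum, in which case the degree is one \cite[Chapter 8]{MW}. So $F_0$ has a strict extremum. If it is a maximum we pass to $\vr^{-1}$, which is generated by $-G-P_{1-t}$.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

We use Proposition \ref{prop:nf} with an integer $N$ to be fixed later. Put $\eta=\operatorname{dist}(\theta,\Z)/100$. Choose a closed disc $D$ around $0\in\R^2$, of area at most one, such that $F_0$ is positive and has no critical point on $D\setminus\{0\}$, and $|\partial_IF|\leq\eta$ on $D$ for small $I$. Since $F_0$ is non-negative and $C^2$, near the origin we have
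\begin{equation}
\label{eq:glaeser}
|\nabla F_0|^2\leq\mathrm{const}\cdot F_0.
\end{equation}

A scale $\delta$ will tend to zero along a sequence. A quantity is \emph{tame} if its absolute value is at most $\delta^{-C}$ for all small $\delta$, where $C$ depends only on exponents that have been explicitly fixed. The point is that {\it $C$ never depends on $N$ or $F$}. How small $\delta$ must be may depend on everything. The letter $M$ stands for various tame bounds.

\subsection{The integrable model}

By an \emph{oval} at $(e,I)$ we mean a component $\ga$ of $\{z\in D;\,F(z,I)=e\}$ containing no critical point of $F(\cdot,I)$, where $e\leq\delta^{1/20}$ and $0\leq I\leq\delta^{1/20}$. Ovals lie in $\{F_0\leq2\delta^{1/20}\}$, so they are closed curves which shrink to the origin as $\delta\to0$. Put
\[
\kappa(\ga)=\min_\ga|\partial_zF|.
\]
Let $A$ be the area enclosed by $\ga$, let $T$ be its period under the flow of $F(\cdot,I)$, and put $B=\oint_\ga\partial_IF\,dt$. On all ovals considered below $F$ increases outwards. Then
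\begin{equation}
\label{eq:ATB}
\partial_eA=T,\qquad\partial_IA=-B,\qquad|B|\leq\eta T.
\end{equation}

\begin{lemma}
\label{lemma:aa}
Suppose that $1/\kappa(\ga)$ is tame. Then $\ga$ continues to a smooth family of closed level curves over a disc in the $(e,I)$-plane of radius $1/M$. On the corresponding subset of $\R^4$ there are symplectic coordinates $(A,\tau,v)\in\R\times\R/\Z\times\C$ with $\pi|v|^2=I$, in which the flow of $G$ is
\[
\vr_G^t(A,\tau,v)=(A,\tau+t\nu,e^{2\pi it\om}v),\qquad\nu=\frac1T,\quad\om=\theta+\frac BT.
\]
The derivatives of each fixed order of $T$, $B$, these coordinates and their inverse are tame.
\end{lemma}

\begin{proof}
In a disc of radius $\mathrm{const}\cdot\kappa$ around a point of $\ga$, the nearby level curves are graphs whose derivatives are bounded by powers of $1/\kappa$. The oval is covered by $O(\kappa^{-2})$ such discs. Integrals along these curves therefore have tame derivatives. This applies to $A$, $T$, $B$ and to the time $\tau$, divided by $T$, elapsed from a fixed transversal.

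Regard $z$ as a function of $(A,\tau,I)$. The Liouville form of the $z$-plane pulls back to $A\,d\tau+\beta\,dI$ plus an exact form, where $\beta$ is again obtained by integration along the curves. Put $v=e^{-2\pi i\beta}w$. Then $G=\theta I+e(A,I)$, and the frequencies follow from \eqref{eq:ATB}.
\end{proof}

A bound on the period does not bound $1/\kappa$, since an oval may pass exponentially close to a saddle. The next lemma says that this is the only problem, and that it is detected by $\partial_e^2T$.

\begin{lemma}
\label{lemma:kappa}
Let $\ga$ be an oval at $(e,I)$ with $T\leq2/\delta$ and $A\geq\delta$.
\begin{itemize}
\item[(a)] If $I=0$ then $\kappa(\ga)\geq\delta^{10}$.
\item[(b)] If $\partial_e^2T$ is tame at $\ga$ then so is $1/\kappa(\ga)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $g=F(\cdot,I)$ and suppose that $|\nabla g(p)|\leq\delta^{10}$ at some $p\in\ga$. We claim that $\det D^2g(p)<-\delta^2$. The matrix $\Lambda=JD^2g(p)$ satisfies $\Lambda^2=-\det D^2g(p)\,\Id$. If the claim fails, $\|e^{t\Lambda}\|=O(1/\delta)$ for $0\leq t\leq2/\delta$. The displacement $\zeta(t)$ of $p$ under the flow satisfies $\dot\zeta=J\nabla g(p)+\Lambda\zeta+O(|\zeta|^2)$, so
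\[
|\zeta(t)|\leq\mathrm{const}\cdot\delta^{-2}\Big(\delta^{10}+\max_{[0,t]}|\zeta|^2\Big).
\]
By continuity $|\zeta|=O(\delta^8)$ during a whole period, contradicting $A\geq\delta$. This proves the claim.

By the inverse function theorem, $p$ is at distance $O(\delta^{-2}|\nabla g(p)|)$ from a critical point of $g$ with $\det D^2g\leq-\delta^2/2$. There is no such point when $I=0$, which proves (a).

To prove (b), let $p_i$ be these saddles. Their mutual distances are at least $\mathrm{const}\cdot\delta^2$. The Morse lemma gives disjoint boxes $\{|x|,|y|\leq r\}$ around them in which $g=g(p_i)+xy$. Here $1/r$ and the derivatives of the charts and of their inverses are tame. The area form is $\rho\,dx\wedge dy$ with $\rho(0)=|\det D^2g(p_i)|^{-1/2}\geq\rho_0$, where $\rho_0>0$ does not depend on $\delta$.

Put $u_i=e-g(p_i)$ and retain only the boxes which meet $\ga$ and have $|u_i|\leq r^2/2$. Outside them $1/|\nabla g|$ is tame on $\ga$, by what we have just proved, and $\ga$ crosses their sides at angles at least $1/M$. So the time spent outside these boxes has a tame second derivative in $e$.

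Consider a passage through a box, say along $xy=u>0$ in the first quadrant. Writing $\rho=\rho(0)+x\rho_1+y\rho_2$, its duration is
\[
t(u)=\rho(0)\log\frac{r^2}{u}+\int_{u/r}^r\rho_1(x,u/x)\,dx+\int_{u/r}^r\rho_2(u/y,y)\,dy.
\]
The second derivatives of the two integrals are bounded by $M/u$. Therefore $t''(u)\geq\rho_0/(2u^2)-M$, and the same holds in the other quadrants. The number of passages is tame and their singular terms have the same sign. Hence $\partial_e^2T\geq\rho_0/(2u_i^2)-M$ for each retained box. So $1/|u_i|$ is tame, and $1/|\nabla g|$ is tame on $\ga$ inside the boxes too.
\end{proof}

\subsection{Persistence of periodic orbits}

The following is a quantitative form of the argument of Birkhoff and Lewis; cf.\ \cite{BL,Mo,BK}.

\begin{lemma}
\label{lemma:persist}
For every $a>0$ there is $N(a)$ such that the following holds for $N\geq N(a)$ and small $\delta$. Let $\ga$ be an oval with $\kappa(\ga)\geq\delta^a$, and let $k\leq\delta^{-a}$ be a positive integer with $k\nu\in\Z$. Assume that either
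\begin{itemize}
\item[(i)] $I=0$, $|\partial_A\nu|\geq\delta^a$ and $\operatorname{dist}(k\om,\Z)\geq\delta^a$, or
\item[(ii)] $I\geq\delta^a$, $k\om\in\Z$ and $|\det\partial(\nu,\om)/\partial(A,I)|\geq\delta^a$.
\end{itemize}
Then $\vr$ has a periodic orbit, different from the origin, in the $\delta$-neighborhood of $\ga\times\{\pi|w|^2=I\}$.
\end{lemma}

\begin{proof}
Tame bounds may depend on $a$ in this proof. By \eqref{eq:glaeser}, the generators of $\II$ are $O(\delta^{1/40})$ on the domain of the coordinates of Lemma \ref{lemma:aa}. So the $C^1$-distance between $\vr$ and $\vr^1_G$ is $O(\delta^{(N-2)/40})$ there. The map $\vr_G^{-k}\vr^k$ is the composition of the maps $\vr_G^{-j-1}\vr\,\vr_G^j$, $0\leq j<k$, and the $\vr_G^j$ have tame derivatives. Thus $\vr^k$ is $M\delta^{(N-2)/40}$-close to $\vr_G^k$ in $C^1$ on a slightly smaller domain.

In case (i), fix $\tau$ and ask that $\vr^k$ preserve $\tau$ and $v$. For $\vr_G^k$ these equations have the solution $(A(\ga),0)$, at which the Jacobian with respect to $(A,v)$ is $k\,\partial_A\nu\oplus(e^{2\pi ik\om}-1)$. In case (ii), write $\vartheta=\arg v/2\pi$, fix $(\tau,\vartheta)$ and ask that $\vr^k$ preserve both angles. The Jacobian with respect to $(A,I)$ is now $k\,\partial(\nu,\om)/\partial(A,I)$. In both cases its inverse is tame. For $N$ large, the implicit function theorem therefore gives a smooth graph $\Gamma$ of solutions for $\vr^k$, over the circle or the torus of angles respectively.

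Let $\lambda=A\,d\tau+I\,d\vartheta$, which is smooth also at $v=0$. It differs from a global primitive of the symplectic form by a closed form, and $\vr^k|_\Gamma$ is homotopic to the inclusion within the coordinate domain. Hence $(\vr^k)^*\lambda-\lambda$ is exact on $\Gamma$ and has a zero there. On $\Gamma$ this form equals
\[
(A\circ\vr^k-A)\,d\tau+(I\circ\vr^k-I)\,d\vartheta,
\]
the second term being absent in case (i). Its zero is a fixed point of $\vr^k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

If the theorem fails, some neighborhood of the origin contains no other periodic orbit. Let $b$ be a large absolute constant, as required in Steps 2 and 3 below. Put $\ep=\delta^b$ and fix $N\geq N(3b)$. Then, for small $\delta$, {\it no oval satisfies the hypotheses of Lemma \ref{lemma:persist} with $a=3b$}. From now on tame bounds are independent of $b$.

\vskip .2cm
\noindent{\bf Step 1: an oval with twist.} For small $e>0$ the set $\{F_0\leq e\}$ is a disc. Denote by $A_0(e)$ its area, so that $T_0=A_0'$ is the period of its boundary. As the minimum is degenerate, $F_0\leq\mathrm{const}\cdot(y^2+|z|^3)$ in suitable linear coordinates. Therefore $A_0(e)\geq\mathrm{const}\cdot e^{5/6}$.

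Fix a small $e_0$. For large $Q$, the function $A_0(e)-Qe^{9/10}$ attains a positive maximum on $[0,e_0]$ at an interior point, which tends to zero as $Q\to\infty$. We take this point as our $\delta$ and write $A_*=A_0(\delta)$, $T_*=T_0(\delta)$. The first order condition reads $T_*=\frac9{10}Q\delta^{-1/10}$. Together with the positivity of the maximum and the second order condition, it gives
\begin{equation}
\label{eq:start}
T_*\geq\delta^{-1/10},\qquad\delta T_*\leq0.9\,A_*\leq1,\qquad T_0'(\delta)\leq-4.
\end{equation}
By Lemmas \ref{lemma:kappa}(a) and \ref{lemma:aa} there is a closed interval $Y$ centered at $\delta$, with $1/|Y|$ tame, such that for $u\in Y$ we have $T_0'(u)\leq-2$, the derivatives of $T_0$ are tame, and $u$, $T_0(u)$, $A_0(u)$ are within one percent of $\delta$, $T_*$, $A_*$.

\vskip .2cm
\noindent{\bf Step 2: the normal frequency is resonant.} We claim that there are $l,m\in\Z$ such that, with $s=m-\theta$,
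\begin{equation}
\label{eq:res}
|B-sT-l|\leq\ep\quad\text{for }e\in Y,\ I=0.
\end{equation}

For these ovals $\nu$ sweeps an interval of length at least $1/M$, and $\om$ is a function of $\nu$ with tame second derivative. Let $k=\lceil\delta^{-2b}\rceil$. Since (i) never holds, for each $j/k$ in this interval there is an integer $n_j$ with $|k\om(j/k)-n_j|\leq1/k$. Then $|n_{j+1}-2n_j+n_{j-1}|\leq M/k<1$, so $n_j=lj+n$ for some integers $l,n$. Interpolating between consecutive points we get
\[
|\om-l\nu-n/k|\leq M/k^2
\]
on the whole interval. The same holds for $k+1$, with integers $l',n'$. Subtracting the two estimates gives first $l=l'$ and then $|n(k+1)-n'k|\leq M$. So $n/k$ is within $M/k$ of the integer $m=n'-n$. Since $B-sT-l=T(\om-l\nu-m)$, the claim follows if $b$ is large. Notice that
\begin{equation}
\label{eq:s}
|s|\geq100\,\eta.
\end{equation}

\vskip .2cm
\noindent{\bf Step 3: the period is almost constant along lines of slope $s$.} If the Jacobian in (ii) vanished identically, the graph of $e(A,I)$ would be a developable surface, ruled by lines along which the frequencies are constant; cf.\ \cite{HN}. We prove an approximate version of this. Put
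\[
I_1=\frac{2}{sT_*}\quad\text{if }s>0,\qquad I_1=\frac{1.05\,\delta}{|s|}\quad\text{if }s<0.
\]
We claim that the ovals of Step 1 continue to a smooth family of ovals at $(u+sI,I)$, for $(u,I)\in Y\times[0,I_1]$, and that
\begin{equation}
\label{eq:boot}
\|T(\cdot,I)-T_0\|_{C^2(Y)}\leq1.
\end{equation}
Here and below $A$, $T$ and $B$ are regarded as functions of $(u,I)$, and subscripts denote derivatives in these variables. By \eqref{eq:start}, $u+sI$ and $I$ are at most $\delta^{1/20}$ on this rectangle.

Suppose that the family exists and satisfies \eqref{eq:boot} on $Y\times[0,I']$, with $I'\leq I_1$. Then $T_u\leq-1$, and $T$ is within two percent of $T_*$. By \eqref{eq:ATB} and \eqref{eq:s},
\begin{equation}
\label{eq:area}
A_I=sT-B,\qquad|B|\leq|s|T/100.
\end{equation}
If $s>0$ the area increases with $I$. If $s<0$ it decreases in total by at most
\[
1.01\cdot1.02\cdot1.05\,\delta T_*<0.98\,A_*.
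\]
In both cases $A\geq A_*/100\geq\delta$. By \eqref{eq:boot} and Lemma \ref{lemma:kappa}(b), $1/\kappa$ is tame on the family, uniformly in $I'$. Lemma \ref{lemma:aa} shows that the family extends beyond $I'$ by an amount independent of $I'$, and that the derivatives of $T$ and $B$ are tame. So are $s$ and $l$, by Step 2. To prove the claim it now suffices to show that \eqref{eq:boot} holds on $[0,I']$ with $1/2$ in place of $1$.

Put $R=B-sT-l$. The equality of the mixed derivatives of $A$ gives
\begin{equation}
\label{eq:TI}
T_I=-R_u.
\end{equation}
The formulas of Lemma \ref{lemma:aa} then give
\[
-T^4\det\frac{\partial(\nu,\om)}{\partial(A,I)}=T_uR_I-T_IR_u=T_uR_I+R_u^2.
\]
We assert that
\begin{equation}
\label{eq:MA}
|T_uR_I+R_u^2|\leq\ep\quad\text{on }Y\times[0,I'].
\end{equation}
Otherwise, increasing $I$ slightly if necessary, we find a disc of radius $\ep/M$ in the $(A,I)$-plane on which $I\geq\ep/M$ and the determinant has absolute value at least $\ep/M$. By the inverse function theorem its image under $(\nu,\om)$ contains a disc of radius $\ep^2/M$. This disc contains a point of $\frac1k\Z^2$ with $k\leq\delta^{-3b}$. The corresponding oval satisfies (ii), which is impossible.

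Let $y(I)=\max_{u\in Y}|R(u,I)|$. The $C^4$-norm of $R(\cdot,I)$ and $1/|Y|$ are tame. As long as $y\leq1$, the Landau--Kolmogorov interpolation inequality therefore gives
\[
\|R(\cdot,I)\|_{C^j(Y)}\leq M\,y(I)^{1-j/4},\qquad0\leq j\leq4.
\]
From \eqref{eq:res}, \eqref{eq:MA} and $T_u\leq-1$ we obtain
\[
y(I)\leq2\ep+M\int_0^Iy^{3/2}.
\]
If $b$ is large then $M(3\ep)^{3/2}<\ep$, and $y\leq3\ep$ on $[0,I']$ by continuity. Finally, by \eqref{eq:TI},
\[
\|T(\cdot,I)-T_0\|_{C^2(Y)}\leq\int_0^I\|R\|_{C^3(Y)}\leq M(3\ep)^{1/4}\leq\tfrac12
\]
for large $b$. The claim is proved.

\vskip .2cm
\noindent{\bf Step 4: the lines are too long.} Consider the oval of the family with $(u,I)=(\delta,I_1)$. If $s>0$ then, by \eqref{eq:area}, it encloses an area of at least $0.99\cdot0.98\cdot sT_*I_1>1$, which exceeds the area of $D$. If $s<0$ it lies on the level $F=-\delta/20$. But on $D$ we have
\[
F(\cdot,I_1)\geq F_0-\eta I_1\geq-1.05\,\delta/100.
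\]
Both cases are contradictory, and the theorem is proved. \qed

\section{Proof of Theorem \ref{thm:three}}
\label{sec:three}

Assume that there are at most two simple closed orbits. Call a simple orbit \emph{visible} if some iterate has non-zero local Floer homology. By (S1), only visible orbits contribute to the equivariant homology. An orbit with $\Delta\leq0$ has local Floer homology in degrees $\leq2$, and in degree $2$ only if it is an SDM. So under (A) or (B) visible orbits have positive mean index.

Fix $j_0$ with $j_0\Delta(x)>5$ for every visible $x$. We consider jumps of the visible orbits, with $\ep$ small and $d$ large. Given a jump, we call $x_i^{k_i}$ the \emph{central iterate} of $x_i$. Let $\iota(x)\in\{0,1,2\}$ be the number of irrational angles of $x$.

\begin{lemma}
\label{lemma:central}
Let $x^k$ be a central iterate.
\begin{itemize}
\item[(a)] If $\iota(x)=1$ then $HF_*(x^k)$ vanishes in even degrees.
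\item[(b)] If $HF_{d+2}(x^k)\neq0$ then $HF_*(x^k)$ is concentrated in this degree, and there are two possibilities. Either $\iota(x)=0$, and at every jump the central iterate of $x$ is an SDM with mean index $d$. Or $\iota(x)=2$, and at an opposite jump $d'$ the central iterate of $x$ is non-degenerate of index $d'-2$.
\end{itemize}
\end{lemma}

\begin{proof}
The rational angles of $x$ do not contribute to $\sigma(x^k)$. Each irrational angle $a$ contributes $\pm1+O(\ep)$, according to the sign of $ka\bmod\Z$.

If $\iota(x)=1$ then $\Delta(x^k)+\sigma(x^k)=d\pm1$. By \eqref{eq:split}, homology in an even degree requires $r(x^k)=1$ and $L_{\pm1}(x^k)\neq0$. The Poincar\'e map of $x^k$ then has index $+1$. Theorem \ref{thm:main} gives infinitely many simple closed orbits, a contradiction.

For (b) we are left with $\iota(x)\in\{0,2\}$. If $\iota(x)=0$ then $k\Delta(x)$ is an integer, hence equal to $d$, and $L_2(x^k)\neq0$. The group $L_*(x^k)\cong L_*(x^q)$ does not depend on the jump. If $\iota(x)=2$, all iterates are non-degenerate and both angles contribute $+1+O(\ep)$. At an opposite jump both contribute $-1+O(\ep)$.
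\end{proof}

For $1\leq j\leq j_0$, the orbits $x^{k\pm j}$ and $x^j$ have the same groups $L_*$ as $x^{\gcd(j,q)}$. Moreover $\sigma(x^{k\pm j})=\pm\sigma(x^j)+O(\ep)$. Hence the degrees in which $HF_*(x^{k\pm j})$ is non-zero are
\begin{equation}
\label{eq:mirror}
d\pm\big(\Delta(x^j)+\sigma(x^j)\big)+h,\qquad\text{where }L_h(x^j)\neq0.
\end{equation}
For $j>j_0$, the bound on the support shows that $x^{k+j}$ contributes only to degrees $\geq d+3$, and $x^{k-j}$ only to degrees $\leq d-3$.

\subsection{Proof of Assertion A}

We first check that only central iterates contribute to the degrees $d$ and $d+2$. By hypothesis, $\Delta(x^j)+\sigma(x^j)+h\geq3$ in \eqref{eq:mirror}. So the degrees of $x^{k+j}$ are at least $d+3$. Those of $x^{k-j}$ are at most $d-3+2h$, and they can reach $d$ only if $x^j$ is an SDM with $\Delta(x^j)=2$.

Suppose that this happens. By (S3), $j$ has a prime factor $p$. The Poincar\'e map of $x^j$ has index one. By Dold's congruences \cite{Do}, that of $x^{j/p}$ has index $1$ modulo $p$, so $HF_*(x^{j/p})\neq0$. But $0<\Delta(x^{j/p})\leq1$. Hence $x^{j/p}$ is not an SDM and its homology lies in degrees $\leq2$, contradicting (A).

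Thus the carriers $\ga_{d+2}$ and $\ga_d$ are central iterates. By Lemma \ref{lemma:central}(b) they are distinct, say $\ga_{d+2}=x^k$ and $\ga_d=y^l$. This holds at every jump, so no central iterate has its homology concentrated in degree $d-2$. Consequently we are in the first case of Lemma \ref{lemma:central}(b). At every jump, then, $\ga_{d+2}$ is the central iterate of $x$ and has mean index $d$, while $\ga_d$ is the central iterate of $y$.

By (S2), $x$ and $y$ have the same ratio of action to mean index. Passing to an opposite jump if necessary, we may assume that
\[
\Delta(\ga_d)=l\Delta(y)\geq d=\Delta(\ga_{d+2}).
\]
So the action of $\ga_d$ is at least that of $\ga_{d+2}$, which contradicts (S2). \qed

\subsection{Proof of Assertion B}

We use the Euler characteristic count of Abreu and Macarini \cite[Lemma 5.1]{AM}, which builds on work of Wang \cite{Wa}. By \eqref{eq:mirror}, the iterates following a central one contribute only to degrees $\geq d+2$. Those preceding it have mean index less than $d$, so they contribute only to degrees $\leq d+1$. Therefore
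\[
\sum_{j\leq d+1}(-1)^jM_j=\sum_ik_i\hat\chi(x_i)-\sum_i\dim SH_{d+2}(x_i^{k_i}).
\]
By (S4), the first sum on the right is an integer within $O(\ep)$ of $d/2$, so it equals $d/2$. On the other hand, $\sum_{j\leq d+1}(-1)^jb_j=d/2-1$. It follows from (S5) and (S1) that at every jump some central iterate has $HF_{d+2}\neq0$.

There is no SDM, so this iterate belongs to an orbit $x$ with $\iota(x)=2$. By Lemma \ref{lemma:central}(b), at an opposite jump the same role is played by a different orbit $y$, and $\iota(y)=2$ as well. All closed orbits are therefore non-degenerate and have even index. By (S5), $M_j=b_j$ for every $j$, so all indexes are at least $4$. Now Assertion A applies and gives the final contradiction. \qed

\end{document}
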